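\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mD}{\mathbb{D}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Corona constants of plane domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that corona data on a plane domain of connectivity $m$ admit solutions whose norm grows with $m$ more slowly than any iterated logarithm, regardless of the geometry of the domain. On $m$-sheeted covers of the disk the growth can be exponential. We deduce this from a similar estimate, at distance $r$ from the boundary, on the complement of an arbitrary compact set. The proof rests on an inequality for the singular values of Hankel forms.
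\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Let $E$ be a nonempty compact subset of the Riemann sphere $\hC$, let $D:=\hC\setminus E$, and let $H^\infty(D)$ be the algebra of bounded analytic functions on $D$. The size of this algebra is measured by the analytic capacity of $E$, which is now fairly well understood: Tolsa \cite{TOL} solved Painlev\'e's problem, and subadditivity was established very recently \cite{SUB}. The dependence on $E$ is nevertheless unstable. Ransford, Younsi and Ai \cite{RYA} showed that analytic capacity can jump along a holomorphic motion, and Younsi \cite{YOU} showed the same for continuous analytic capacity.

Much less is known about the algebraic structure of $H^\infty(D)$, where the central question asks for an estimate that is insensitive to the shape of $E$. A vector $f=(f_1,\dots,f_n)$ of analytic functions on $D$ is called \textit{corona data} if
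\begin{equation}\label{data}
\delta\le |f|\le 1\quad\mbox{on } D
\end{equation}
for some $\delta>0$. A \textit{solution} is a vector $g$ of analytic functions with
$$f_1g_1+\dots+f_ng_n=1.$$
The \textit{corona problem} asks whether there is always a bounded solution.

Carleson \cite{CAR} proved that on simply connected domains there is one, with a bound depending only on $n$ and $\delta$. The answer is also positive for finitely connected domains \cite{STO}, for Denjoy domains \cite{GJ}, and for several other special classes \cite{JM,HAN,NEW}. For general plane domains the problem is open. Let $C(m,n,\delta)$ be the best bound for solutions that is valid on all domains whose complement has at most $m$ components. Gamelin \cite{GAM} showed that it is finite, and that the corona theorem holds for all plane domains if and only if it stays bounded as $m\to\infty$.

\begin{question}
How fast can $C(m,n,\delta)$ grow with $m$?
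\end{question}

Explicit bounds follow from the work of Hara and Nakai \cite{HN}, by viewing the domain as an $m$-sheeted cover of the unit disk $\mD$. Such arguments cannot give less than exponential growth, as a variant of Cole's example \cite{GAM2} shows. On the surface $w^m=B(z)$ in $\mD^2$, where $B(z)=(z^m-2^{-m})/(1-2^{-m}z^m)$, the vector $(z,w)$ is bounded away from zero uniformly in $m$. If $zg_1+wg_2=1$, then the average of $wg_2$ over the sheets is divisible by $B$ and equals $1$ at the origin, so $\|g_2\|_\infty\ge2^m$. We are not aware of an earlier subexponential bound for plane domains.

Write $\Log t:=\log(2+t)$, and let $\Log_j$ be the $j$-th iterate of $\Log$.

\begin{theorem}\label{main}
For all $j,n\ge1$ and $\delta>0$ there is a constant $C$ such that
$$C(m,n,\delta)\le C\Log_j m\qquad(m\ge1).$$
\end{theorem}

In particular, the bound is uniform along every holomorphic motion of the complement. It is deduced from a result with no assumption on $E$ at all.

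\begin{theorem}\label{scales}
Let $E\subset\hC$ be compact and nonempty, and let $f$ satisfy \eqref{data}. For $0<r<1$, let $D_r$ be the set of points at chordal distance more than $r$ from $E$. Then for every $j\ge1$ there is a solution $g$ on $D_r$ with
$$|g|\le C\Log_j(1/r),$$
where $C$ depends only on $j$, $n$ and $\delta$.
\end{theorem}

These theorems do not settle the corona problem, since the bounds still tend to infinity.

Let us describe the proof. By duality we must estimate a linear functional of a test function in terms of $\|\db\Psi\|_1$, for an associated function $\Psi$. We examine $\Psi$ at every location and scale, using the local averages
$$A_k[v]:=2^k\,\omega_k*|v|,\qquad \omega_k(z):=4^k(1+2^k|z|)^{-7/2}.$$
Wherever $f$ takes essentially a bounded number of values on the set where $\Psi$ is large, there is a good local solution made of polynomials in $f$. The next proposition says that the total error in this description is very small.

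\begin{proposition}\label{key}
For every $j\ge1$ there are $d$ and $C$ with the following property. If $u\in C_c^\infty(\mC)$, and $f$ is a scalar analytic function with $|f|\le1$ near the support of $u$, then
$$\sum_{k=0}^N\int_\mC\min_P A_k[P(f)u](x)\,dA(x)\le C\Log_j(N)\,\|\db u\|_1\qquad(N\ge1).$$
The minimum is over polynomials of degree at most $d$ whose coefficient vector has length one.
\end{proposition}

The reason is that the matrix $(f^{a+b}u)_{a,b}$ has rank one at every point. This is where we use that a plane domain has a single sheet. The local solutions are then patched together, without further loss, by a convexity argument. Finally, cutting and rescaling reduce a domain of connectivity $m$ to one with $O(m^3)$ scales.

The use of $\db$ and duality in the corona problem goes back to H\"ormander and Wolff; see \cite[Chapter VIII]{GAR}. The patching argument is of Bellman function type (compare \cite{TW}). Playing a pointwise algebraic constraint against a differential one is the idea behind compensated compactness \cite{TAR}.

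Section \ref{sec2} contains preliminaries. Proposition \ref{key} is proved in Section \ref{sec3}, Theorem \ref{scales} in Section \ref{sec4} and Theorem \ref{main} in Section \ref{sec5}.

\section{Notation and preliminaries}\label{sec2}

\subsection{Notation}
Integrals over $\mC$ are taken with respect to area. For vectors, $|\cdot|$ is the Euclidean norm and $v\cdot w:=\sum v_aw_a$. For a polynomial, $\|P\|$ is the Euclidean norm of its coefficients; for bounded degrees we have $\|PQ\|\asymp\|P\|\|Q\|$. Implicit constants depend only on $j$, $n$, $\delta$ and the degrees involved. The \textit{holes} of a domain are the components of its complement in $\hC$.

For $u\in C_c^\infty(\mC)$ we have Cauchy's formula $u=\frac1{\pi z}*\db u$, and hence
\begin{equation}\label{cauchy}
\int_{B(x,\rho)}|u|\lesssim\rho\,\|\db u\|_1 .
\end{equation}

\subsection{The dual problem}
Let $f$ be analytic on an open set $\Omega$, with $\delta/2\le|f|\le2$. Put $\Phi(w):=\overline w/|w|^2$, so that $w\cdot\Phi(w)=1$, and define the conformal invariant
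$$\kappa(\Omega,f):=\inf\Big\{\sup_\Omega|g-\Phi(f)|: g\mbox{ is a solution on }\Omega\Big\}.$$
Since $|\Phi(f)|\le 2/\delta$, it suffices to bound $\kappa$. If $\Omega\subset\mC$ and $\psi\in C_c^\infty(\Omega,\mC^n)$, set
$$\Lambda(\psi):=\int\Phi(f)\cdot\db\psi,\qquad\|\psi\|_f:=\int\dist(\db\psi,\mC f),\qquad\Psi_{ab}:=f_a\psi_b-f_b\psi_a .$$
We have $|\Psi|\asymp\dist(\psi,\mC f)$ and $|\db\Psi|\asymp\dist(\db\psi,\mC f)$. Therefore $\|\psi\|_f\asymp\|\db\Psi\|_1$, and
\begin{equation}\label{syz}
|H\cdot\psi|\lesssim|H||\Psi|,\quad|H\cdot\db\psi|\lesssim|H||\db\Psi|\qquad\mbox{wherever }H\cdot f=0 .
\end{equation}
Also, if $\chi$ is smooth and $0\le\chi\le1$, then
\begin{equation}\label{cut}
\|\chi\psi\|_f+\|(1-\chi)\psi\|_f\le\|\psi\|_f+C\int|\nabla\chi||\Psi| .
\end{equation}

\begin{lemma}\label{dual}
The number $\kappa(\Omega,f)$ is the least $\kappa$ such that $|\Lambda(\psi)|\le\kappa\|\psi\|_f$ for all $\psi$.
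\end{lemma}

\begin{proof}
If $g$ is a solution, then $\Lambda(\psi)=\int(\Phi(f)-g)\cdot\db\psi$ and $f\cdot(\Phi(f)-g)=0$. This gives one inequality. Conversely, the Hahn--Banach theorem gives a measurable $H$ with $|H|\le\kappa$, $f\cdot H=0$ and $\Lambda(\psi)=\int H\cdot\db\psi$ for all $\psi$. By Weyl's lemma, $\Phi(f)-H$ is a solution.
\end{proof}

\subsection{Averaging over finer scales}
Let $p$ be the probability density on $\mC$ with Fourier transform $\exp(-|\xi|^{1/2})$. It is radial, and
$$p(z)\asymp(1+|z|)^{-5/2},\qquad|\nabla p(z)|\lesssim(1+|z|)^{-7/2};$$
see \cite{BG} and \cite[Lemma 5]{BJ}. Put $p_k(z):=4^kp(2^kz)$. Then
\begin{equation}\label{charge}
|p_k*\db v|\lesssim A_k[v].
\end{equation}
For $l>k$ we have $p_k=q_{k,l}*p_l$, where the probability density $q_{k,l}$ is a dilate of $p_k$ by a factor bounded above and below.

Given a pair $(k,x)$ and a sequence $X=(X_l)$ of functions on $\mC$, define
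$$\mE X:=c\sum_{l>k}2^{-(l-k)/2}(q_{k,l}*X_l)(x),$$
with $c$ chosen so that $\mE1=1$. This is an expectation over pairs $(l,y)$, and it has two properties.
\begin{enumerate}[\rm(P1)]
\item If $X_l=p_l*\sigma$ with $\sigma\in L^1$, then $\mE X=X_k(x)$.
\item If $\|X_l\|_1\le M$ for all $l$, then $\big|\sum_{k=0}^N\int(\mE X-X_k(x))\,dA(x)\big|\lesssim M$.
\end{enumerate}
Property (P2) holds because the terms with $l-k=h$ telescope to at most $2ch2^{-h/2}M$.

We call $a+bz+c\overline z$ an \textit{affine function}. These form a space of dimension three.

\begin{lemma}\label{approx}
Fix $(k,x)$. To each $u\in C_c^\infty(\mC)$ one can assign an affine function $\ell[u]$, depending linearly on $u$, so that
$$A_k[u-\ell[u]](x)\lesssim\mE|p_l*\db u| .$$
\end{lemma}

\begin{proof}
By scaling and translation, take $k=0$ and $x=0$. Writing $u=p_1*u+\sum_{l\ge2}(p_l-p_{l-1})*u$ gives
$$u=\sum_{l\ge1}K_l*(p_l*\db u),$$
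where $K_1(z)=1/(\pi z)$ and, since $q_{l-1,l}$ is radial,
$$K_l(z)=(K_1-q_{l-1,l}*K_1)(z)=\frac1{\pi z}\int_{|\zeta|>|z|}q_{l-1,l}\qquad(l\ge2).$$
The bounds for $p$ give
$$|\nabla^iK_l(z)|\lesssim2^{-l/2}|z|^{-i}(|z|^{-1}+|z|^{-3/2})\qquad(i=0,1,2).$$
For $|\zeta|\ge2$, let $t_{l,\zeta}$ be the first-order Taylor polynomial of $z\mapsto K_l(z-\zeta)$ at $0$. For $|\zeta|<2$, let $t_{l,\zeta}:=0$. We claim that
$$\int|K_l(z-\zeta)-t_{l,\zeta}(z)|\,\omega_0(z)\,dA(z)\lesssim2^{-l/2}(1+|\zeta|)^{-5/2}\asymp2^{-l/2}q_{0,l}(\zeta).$$
This is clear for $|\zeta|<2$. Otherwise, bound the difference by $C2^{-l/2}|z|^2|\zeta|^{-3}$ on $|z|\le|\zeta|/2$, and estimate the two terms separately on the complement. Now take $\ell[u]:=\sum_l\int t_{l,\zeta}\,(p_l*\db u)(\zeta)\,dA(\zeta)$.
\end{proof}

\subsection{Singular values}
Let $s_1(B)\ge s_2(B)\ge\cdots$ be the singular values of a bilinear form $B$ on a finite-dimensional Hilbert space. The Ky Fan norm $\|B\|_{(i)}:=s_1(B)+\dots+s_i(B)$ is the maximum of $\re\sum_{a\le i}B(u_a,v_a)$ over pairs of orthonormal systems \cite{BHA}.

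\begin{lemma}\label{kyfan}
Let $B$ be a random bilinear form with mean $V$. Put $s_i:=s_i(V)$, and choose orthonormal bases with $V(e_i,e_h')=s_i\delta_{ih}$. Let
$$\Gamma:=\sum_i\big(\mE\|B\|_{(i)}-\|V\|_{(i)}\big).$$
Then $|\mE s_i(B)-s_i|\le\Gamma$. Moreover, each of
$$\mE|B(e_i,e_i')-s_i(B)|,\qquad\mE|B(e_i,y')|,\qquad\mE|B(y,e_i')|$$
is $\lesssim\sqrt{\Gamma s_i}+\Gamma$, whenever $y$ and $y'$ are unit vectors in the spans of $(e_h)_{h>i}$ and $(e'_h)_{h>i}$ respectively.
\end{lemma}

\begin{proof}
The variable $R_i:=\|B\|_{(i)}-\re\sum_{a\le i}B(e_a,e_a')$ is nonnegative and has mean at most $\Gamma$. Also $s_i(B)-\re B(e_i,e_i')=R_i-R_{i-1}$, with $R_0:=0$. This gives the first assertion, and bounds the real part of $B(e_i,e_i')-s_i(B)$.

Let $0<t\le1$. In the variational formula for $\|B\|_{(i)}$, replace $e_i'$ by $\sqrt{1-t^2}\,e_i'+t\zeta y'$, with a suitable unimodular $\zeta$. We get
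$$t|B(e_i,y')|\le R_i+(1-\sqrt{1-t^2})\re B(e_i,e_i').$$
Thus $\mE|B(e_i,y')|\le\Gamma/t+ts_i$, and we optimize in $t$. The bound for $B(y,e_i')$ is symmetric. Replacing $e_i'$ by its multiples with factor $\sqrt{1-t^2}\pm t\sqrt{-1}$ gives the same bound for $\im B(e_i,e_i')$.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{sec3}

\begin{proof}
Put $\sigma:=\db u$ and normalize $\|\sigma\|_1=1$. Let $a_d=a_d(k,x)$ be the minimum in the proposition, and write $\Sigma X:=\sum_{k=0}^N\int X(k,x)\,dA(x)$.

Among polynomials of degree at most three there is one of norm one with $\ell[P(f)u]=0$. By Lemma \ref{approx}, $a_3\lesssim(p_k*|\sigma|)(x)$, so $\Sigma a_3\lesssim N$. It therefore suffices to prove that, for every $d$,
\begin{equation}\label{iterate}
\Sigma a_{2d+16}\lesssim\Log(\Sigma a_d).
\end{equation}

On the polynomials of degree at most $d+8$, consider the Hankel forms
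$$V_l(y)(F,G):=p_l*\big(F(f)G(f)\sigma\big)(y)=p_l*\db\big(F(f)G(f)u\big)(y).$$
Fix $(k,x)$. Under $\mE$, the random form $B=V_l(y)$ has mean $V=V_k(x)$, by (P1). We use the notation of Lemma \ref{kyfan}. By (P2),
\begin{equation}\label{gain}
\Sigma\Gamma\lesssim1 .
\end{equation}

\medskip
\noindent\textit{Step 1: comparing $a_d$ with singular values.} We claim that
\begin{equation}\label{compare}
s_{d+1}\lesssim a_d,\qquad a_{2d+16}\lesssim s_{d+5}+\Gamma .
\end{equation}
Let $P$ attain $a_d$. Its multiples form a subspace of codimension at most $d$. By \eqref{charge}, $|V(F,G)|\lesssim a_d\|F\|\|G\|$ when $G$ lies in this subspace. This proves the first inequality.

The span of $(e'_h)_{h>d+5}$ has dimension four, so it contains a unit vector $y'$ with $\ell[e_{d+5}(f)y'(f)u]=0$. The product $e_{d+5}y'$ has degree at most $2d+16$ and norm comparable to one. Lemmas \ref{approx} and \ref{kyfan} now give the second inequality.

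\medskip
\noindent\textit{Step 2: the singular values vary almost proportionally.} Let $0<\lambda\le1/2$ and $I:=\{d+1,\dots,d+5\}$. For $i\in I$ put
$$s:=s_{d+1},\qquad t_i:=s_i+\lambda s,\qquad\rho_i:=t_i/s\in[\lambda,2],$$
with $\rho_i:=1$ if $s=0$. Let $s(B)$ and $t_i(B)$ be the corresponding quantities for $B$. Define
$$\Delta:=\sum_{i\in I}\mE\Big(\sqrt{t_i(B)}-\sqrt{\rho_is(B)}\Big)^2 .$$
Let $\varphi(t,s):=t\log(t/s)$, with $\varphi(0,0):=0$. The elementary inequality $(\sqrt a-\sqrt b)^2\le a\log(a/b)-a+b$ gives
$$\Big(\sqrt{t_i(B)}-\sqrt{\rho_is(B)}\Big)^2\le\varphi(t_i(B),s(B))-(1+\log\rho_i)\,t_i(B)+\rho_is(B).$$
The right side vanishes for $B=V$. Taking expectations and using the first assertion of Lemma \ref{kyfan}, we obtain
$$\Delta\le\sum_{i\in I}\big(\mE\,\varphi(t_i(B),s(B))-\varphi(t_i,s)\big)+C\log(1/\lambda)\,\Gamma .$$
Since $|\varphi(t,s)|\lesssim s$ for $0\le t\le2s$, property (P2) applies to the sum. With \eqref{gain}, this gives
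\begin{equation}\label{entropy}
\Sigma\Delta\lesssim\log(1/\lambda).
\end{equation}

\medskip
\noindent\textit{Step 3: using that the rank is one.} We claim that
\begin{equation}\label{rank}
s_{d+5}\lesssim\Gamma+\Delta+\lambda s .
\end{equation}
Suppose that $s_{d+5}>0$ and that $\Gamma+\Delta+\lambda s\le\epsilon^2s_{d+5}$, where $0<\epsilon<1$. We show that $\epsilon\gtrsim1$. We may take $k=0$ and $x=0$. Consider the $5\times5$ matrices
$$U(z):=\Big(\frac{e_i(f)e_h'(f)u}{\sqrt{s_is_h}}\Big)_{i,h\in I},\qquad\widetilde B:=p_l*\db U=\Big(\frac{B(e_i,e_h')}{\sqrt{s_is_h}}\Big)_{i,h\in I}.$$
At every point $U$ has rank at most one, while $(p_0*\db U)(0)=\mathrm{Id}$.

By Lemma \ref{kyfan}, $\mE|\widetilde B_{ih}|\lesssim\epsilon$ for $i\ne h$, and $\mE|\widetilde B_{ii}-s_i(B)/s_i|\lesssim\epsilon$. By the Cauchy--Schwarz inequality,
$$\mE\Big|s_i(B)-\frac{s_i}{s}s(B)\Big|=\mE|t_i(B)-\rho_is(B)|\lesssim\sqrt{\Delta(t_i+\Gamma)}\lesssim\epsilon s_i .$$
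So $\mE|\widetilde B_{ii}-\widetilde B_{hh}|\lesssim\epsilon$ for all $i,h\in I$. Let $v$ be the first diagonal entry of $U$. Applying Lemma \ref{approx} to the entries of $U-v\,\mathrm{Id}$, we can write
$$U=v\,\mathrm{Id}+L+X,\qquad L\mbox{ affine},\qquad A_0[X](0)\lesssim\epsilon .$$

Choose points $z_1,z_2,z_3$, within $1/10$ of $0$, $1$ and $\sqrt{-1}$ respectively, at which $|X|\lesssim\epsilon$. Let $b_1,b_2,b_3$ be the affine functions with $b_a(z_c)=\delta_{ac}$; they are $O(1+|z|)$. For a function $F$ write $F^\circ:=F-\sum_ab_aF(z_a)$. Then $L^\circ=0$, so
$$U^\circ=v^\circ\,\mathrm{Id}+X^\circ,\qquad A_0[X^\circ](0)\lesssim\epsilon .$$
The matrix $U^\circ(z)$ has rank at most four, so it has a kernel. Hence $|v^\circ|\le|X^\circ|$ everywhere, and $A_0[U^\circ](0)\lesssim\epsilon$. By \eqref{charge},
$$\mathrm{Id}=(p_0*\db U)(0)=\sum_{a=1}^3(\db b_a)\,U(z_a)+O(\epsilon).$$
The sum has rank at most three, so $\epsilon\gtrsim1$. This proves \eqref{rank}.

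\medskip
Combining \eqref{gain}--\eqref{rank} yields $\Sigma a_{2d+16}\lesssim\log(1/\lambda)+\lambda\Sigma a_d$. The choice $\lambda=(2+\Sigma a_d)^{-1}$ gives \eqref{iterate}.
\end{proof}

\section{Proof of Theorem \ref{scales}}\label{sec4}

We may assume $n\ge2$. We shall prove that if $\Omega\subset\mD$ is open, $f$ satisfies \eqref{data} on $\Omega$, and $\psi\in C_c^\infty(\Omega,\mC^n)$ is supported at distance at least $2^{-N}$ from $\partial\Omega$, then
\begin{equation}\label{goal}
|\Lambda(\psi)|\lesssim\Log_j(N)\,\|\psi\|_f .
\end{equation}
This implies the theorem. Indeed, rotate the sphere so that $\infty\in E$, and let $\Omega:=(r/4)D_{r/2}\subset\mD$. The set $(r/4)D_r$ lies at distance at least $r^2/16$ from $\partial\Omega$, and Lemma \ref{dual} applies to it.

\begin{proof}[Proof of \eqref{goal}]
Normalize $\|\db\Psi\|_1=1$. Let $\alpha_k(x)$ be the sum of the minima in Proposition \ref{key} over all pairs $(f_l,\Psi_{ab})$. Then
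\begin{equation}\label{alpha}
\sum_{k=0}^N\int\alpha_k\lesssim\Log_j(N).
\end{equation}

\medskip
\noindent\textit{Step 1: local polynomial solutions.} Fix $(k,x)$, and write $\alpha:=\alpha_k(x)$ and $A[\cdot]:=A_k[\cdot](x)$. For each $l$, multiply together the minimizing polynomials for the pairs $(f_l,\Psi_{ab})$. Then discard the roots of modulus greater than $2$, make the result monic, and multiply by a power of the variable. On the closed unit disk, the last three operations increase the modulus by at most a constant factor. We obtain monic polynomials $Q_1,\dots,Q_n$ of a fixed degree $d$, independent of $(k,x)$, with roots in $\overline B(0,2)$ and
$$A[Q_l(f_l)\Psi]\lesssim\alpha .$$

Let $\cP$ be the space of polynomials in $w\in\mC^n$ of degree less than $d$ in each variable. Dividing a polynomial $F$ of bounded degree by $Q_1(w_1),\dots,Q_n(w_n)$ leaves a remainder $\widehat F\in\cP$, depending linearly on $F$, with
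\begin{equation}\label{rem}
\|\widehat F\|\lesssim\|F\|,\qquad A[(F-\widehat F)(f)\Psi]\lesssim\alpha\|F\| .
\end{equation}

For a vector $G$ of polynomials, put
$$P_G:=1-w\cdot G,\qquad H_G:=G+P_G\Phi,\qquad a(G):=A[P_G(f)\Psi].$$
Then $w\cdot H_G=1$, and $a(G)$ is a convex function of $G$.

Let $P^0(w):=\prod_l\prod_t(1-w_l/t)$, where $t$ runs over the roots of $Q_l$ with $|t|\ge\delta/(2\sqrt n)$, counted with multiplicity. If $\delta\le|w|\le1$, then $|w_l|\ge\delta/\sqrt n$ for some $l$, and for this $l$ we have $|P^0(w)|\lesssim|Q_l(w_l)|$. Since $P^0(0)=1$, we can write $P^0=P_{G^0}$ with $G^0$ of bounded degree and norm, and $a(G^0)\lesssim\alpha$.

For $U\in\cP^n$, let $U^\sharp\in\cP^n$ be the remainder of $U+P_UG^0$. Since $P_{U+P_UG^0}=P_UP^0$, it follows from \eqref{rem} that
\begin{equation}\label{sharp}
\|U^\sharp\|\lesssim1+\|U\|,\qquad a(U^\sharp)\lesssim(1+\|U\|)\alpha .
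\end{equation}

\medskip
\noindent\textit{Step 2: an extremal problem.} Let $h_k(z):=\pi^{-1}4^k\exp(-4^k|z|^2)$. Then $h_k=\eta_k*h_{k+1}$ for a Gaussian density $\eta_k$, and
\begin{equation}\label{gauss}
|h_k*\db v|+2^kh_k*|v|+\eta_k*A_{k+1}[v]\lesssim A_k[v].
\end{equation}
Define
$$Y_k[H]:=h_k*\db\big(H(f)\cdot\psi\big).$$
Let $T=T_k(x)$ be the linear map sending $G\in\cP^n$ to the Euclidean vector with entries
$$h_k*\big(F(f)G_c(f)\,\db\Psi_{ab}\big)(x),$$
where $F$ runs over the monomials of $\cP$ and $1\le a,b,c\le n$. For constants $R$ and $M$ to be chosen, and $\|G\|\le R/2$, set
$$J(G)=J_k(x,G):=\re Y_k[H_G](x)+R^2\big\|T(\mathrm{Id}-R^{-2}GG^*)^{1/2}\big\|_{\rm tr},$$
$$\mathcal B_k(x):=\max_{\|G\|\le R/2}\big(J(G)-Ma(G)\big).$$
Here $\|\cdot\|_{\rm tr}$ is the trace norm, and $GG^*$ is the rank-one operator $X\mapsto\langle X,G\rangle G$ on $\cP^n$.

\medskip
\noindent\textit{Claim. One can choose $R$ and $M$, depending only on $j,n,\delta$, so that every maximizer $G$ satisfies $a(G)\lesssim\alpha$.}

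\medskip
In the proof of the claim, implicit constants do not depend on $R$ or $M$, and $\mathcal E$ denotes a quantity bounded by $C(R)(\alpha+a(G))$.

Let $s_1\ge s_2\ge\cdots$ be the eigenvalues of $|T|=(T^*T)^{1/2}$, and let $g_1,g_2,\dots$ be the coordinates of $G$ in a corresponding orthonormal eigenbasis. For an index $i$, write $G=U+W$, where $U$ consists of the first $i-1$ components. We allow $U=G$. Put
$$\beta:=\|TW\|,\qquad G':=U^\sharp,\qquad Z:=G'-U .$$
We estimate the derivative of $J$ at $G$ in the direction $G'-G=Z-W$.

The vector $Z$ is the remainder of $P_UG^0=P_GG^0+(w\cdot W)G^0$. Apply \eqref{rem} and \eqref{gauss}, first to this vector and then to the polynomials that multiply the components of $W$. This gives
$$\|TZ\|\lesssim\beta+\mathcal E,\qquad\|Z\|\lesssim1+\|U\| .$$

The first term of $J$ is affine in $G$, and
$$H_{G'}-H_G=\big[(w\cdot G)G'-(w\cdot G')G\big]+\big[P_G(G'-\Phi)-P_{G'}(G-\Phi)\big].$$
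The second bracket has zero product with $w$. By \eqref{syz}, \eqref{sharp} and \eqref{gauss}, it contributes $\mathcal E$ to $Y_k$. The product of the first bracket, evaluated at $f$, with $\psi$ is
$$\sum_{a,b}G_a(f)G_b'(f)\Psi_{ab}=\sum_{a,b}(G-G')_a(f)\,G_b'(f)\Psi_{ab},$$
by the antisymmetry of $\Psi$. Therefore
$$|Y_k[H_{G'}-H_G](x)|\lesssim\|G'\|\,\|T(G'-G)\|+\mathcal E\lesssim(1+\|U\|)\beta+\mathcal E .$$

The second term of $J$ is $R^2\operatorname{tr}K^{1/2}$, where $K:=TT^*-R^{-2}(TG)(TG)^*$ satisfies $\frac34TT^*\le K\le TT^*$. Its derivative in a direction $X$ is $-\re\langle SG,X\rangle$, where $S:=T^*K^{-1/2}T$ and the inverse is taken on the range of $T$. The operator $S$ is self-adjoint, and $\|SX\|\le2\|TX\|$. By operator monotonicity of the square root, $S\ge|T|$. Hence
$$-\re\langle S(U+W),Z-W\rangle\ge\langle|T|W,W\rangle-2\|U\|(\beta+\|TZ\|)-2\beta\|Z\| .$$
Altogether, the derivative of $J$ in the direction $G'-G$ is at least
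\begin{equation}\label{deriv}
\langle|T|W,W\rangle-C_1(1+\|U\|)\beta-\mathcal E,
\end{equation}
with $C_1$ independent of $R$.

Now take $i$ to be the first index for which $|g_i|>C_1(1+\|U\|)$. If there is none, take $U=G$, so that $W=0$. In both cases, induction on the coordinates shows that $\|U\|\le C_2$, where $C_2$ depends only on $C_1$ and $\dim\cP^n$. In the first case,
$$\beta^2\le s_i\langle|T|W,W\rangle,\qquad s_i|g_i|^2\le\langle|T|W,W\rangle,$$
so that $\beta|g_i|\le\langle|T|W,W\rangle$. Thus in both cases \eqref{deriv} is at least $-\mathcal E$.

Using \eqref{sharp}, fix $R$ so large that $\|U\|\le C_2$ implies $\|U^\sharp\|\le R/2$. The segment from $G$ to $G'$ is then admissible. Maximality of $G$ and convexity of $a$ give
$$M\big(a(G)-a(G')\big)\le C_3(\alpha+a(G)),$$
with $C_3$ independent of $M$. Since $a(G')\lesssim\alpha$, the claim follows with $M:=2C_3$.

\medskip
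\noindent\textit{Step 3: summing over scales.} For fixed $G$ we have $Y_k[H_G]=\eta_k*Y_{k+1}[H_G]$ and $T_k=\eta_k*T_{k+1}$. The second term of $J$ is a seminorm of $T$, so $J_k(\cdot,G)\le\eta_k*J_{k+1}(\cdot,G)$. Taking for $G$ a maximizer at $(k,x)$, and using \eqref{gauss} and the claim, we find
$$\mathcal B_k(x)\le\eta_k*\mathcal B_{k+1}(x)+M\,\eta_k*A_{k+1}[P_G(f)\Psi](x)\le\eta_k*\mathcal B_{k+1}(x)+C\alpha_k(x).$$
The functions $\mathcal B_k$ are integrable, so
\begin{equation}\label{tele}
\int\mathcal B_0\le\int\mathcal B_N+C\sum_{k<N}\int\alpha_k .
\end{equation}

Testing with $G=0$ gives $\mathcal B_0\ge\re Y_0[\Phi]-MA_0[\Psi]$. Here $\int Y_0[\Phi]=0$, and $\int A_0[\Psi]\lesssim\|\Psi\|_1\lesssim1$ by \eqref{cauchy}. Hence $\int\mathcal B_0\ge-C$.

At the last scale, we use the identity
$$\db\big(H_G(f)\cdot\psi\big)=\Phi(f)\cdot\db\psi+(H_G-\Phi)(f)\cdot\db\psi+P_G(f)\,\db(\Phi\circ f)\cdot\psi .$$
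Both $(H_G-\Phi)(f)$ and $\db(\Phi\circ f)$ have zero product with $f$. Also $|\db(\Phi\circ f)|\lesssim|f'|\lesssim2^N$ on the support of $\psi$. By \eqref{syz}, \eqref{gauss} and the claim,
$$\mathcal B_N\le\re h_N*\big(\Phi(f)\cdot\db\psi\big)+Ch_N*|\db\Psi|+C\alpha_N .$$
Integrating, and using \eqref{tele} and \eqref{alpha}, we get $\re\Lambda(\psi)\ge-C\Log_j(N)$. Applying this to the unimodular multiples of $\psi$ proves \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec5}

In this section $\delta/2\le|f|\le2$, and $L$ is a large integer. Implicit constants do not depend on $m$ or $L$. Passing to $f/2$ shows that \eqref{goal} remains valid for such data.

Call an annulus $\{\rho<|z-x|<2^L\rho\}$ \textit{splitting} for a domain if each of its two complementary components meets at least two holes, and some hole meets both components.

\begin{lemma}\label{split}
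Let $\Omega\subset\mD$ be a domain with $m$ holes and a splitting annulus. Then $\kappa(\Omega,f)\le(1+C/L)\sup\kappa(\Omega',f)$, where $\Omega'$ runs over the subdomains with at most $m-1$ holes.
\end{lemma}

\begin{proof}
Translate so that $x=0$. Let $\theta$ be a standard cutoff supported in the annulus and equal to one on $2\rho\le|z|\le2^{L-1}\rho$. By \eqref{cauchy}, $\|\db(\theta\Psi)\|_1\lesssim\|\psi\|_f$. Since a hole crosses the annulus, $\sqrt z$ has a single-valued branch near the support of $\theta\Psi$. Cauchy's formula for $\sqrt z\,\theta\Psi$ gives
$$\int\frac{|\theta\Psi|}{|z|}\le\frac1\pi\iint\frac{|\zeta|^{1/2}\,|\db(\theta\Psi)(\zeta)|}{|z|^{3/2}|z-\zeta|}\,dA(z)\,dA(\zeta)\lesssim\|\psi\|_f .$$
So for some $t=2^i\rho$ with $1\le i\le L-2$, we have $t^{-1}\int_{t<|z|<2t}|\Psi|\lesssim\|\psi\|_f/L$.

By \eqref{cut}, $\psi$ is the sum of two functions, supported in $\Omega\cap B(0,2t)$ and in $\Omega\setminus\overline B(0,t)$, whose seminorms add up to at most $(1+C/L)\|\psi\|_f$. In the complement of each of these open sets, two holes of $\Omega$ have been joined. Their components therefore have at most $m-1$ holes, and Lemma \ref{dual} completes the proof.
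\end{proof}

By a \textit{circle domain} we now mean a domain whose holes are $E_1=\hC\setminus\mD$ and closed disks $E_2,\dots,E_m$ of positive radius, with $0\in E_2$. We assign the radius $1$ to $E_1$.

\begin{lemma}\label{fat}
If all radii and all distances between holes of a circle domain $\Omega$ are at least $r$, then $\kappa(\Omega,f)\lesssim\Log_j\big(\log(m/r)\big)$.
\end{lemma}

\begin{proof}
Let $t:=r/(10m)$ and $W_i:=\{t<\dist(z,E_i)<2t\}$. For $z\in W_i$, choose $z^*\in E_i$ with $\dist(z^*,\Omega)=t$ and $|z-z^*|\le3t$. Since $\Psi(z^*)=0$, subtracting Cauchy's formulas at $z$ and $z^*$ gives
$$|\Psi(z)|\lesssim\int\frac{t\,|\db\Psi(\zeta)|}{|z-\zeta|(t+|z-\zeta|)}\,dA(\zeta).$$
The area of $W_i\cap B(\zeta,s)$ is $O(\min(s^2,ts))$. Hence
$$\frac1t\sum_i\int_{W_i}|\Psi|\lesssim\int\sum_i\frac{t}{t+\dist(\zeta,E_i)}\,|\db\Psi(\zeta)|\,dA(\zeta)\lesssim\|\psi\|_f,$$
because at most one hole lies within $r/3$ of $\zeta$.

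By \eqref{cut}, we can write $\psi$ as a function supported at distance at least $t$ from $\partial\Omega$, plus functions supported in the disjoint collars $\{0<\dist(z,E_i)<3t\}$, with total seminorm $O(\|\psi\|_f)$. Estimate \eqref{goal} applies to the first function. Split each of the others by an angular cutoff into two pieces supported in simply connected domains. By \eqref{cauchy} and \eqref{cut}, this multiplies the seminorm by at most a constant. Carleson's theorem and Lemma \ref{dual} apply to these pieces.
\end{proof}

For a nonempty set $S\subset\{2,\dots,m\}$, let $E_S$ be the union of the corresponding holes. Let $\rho:=\diam E_S$, let $R$ be the distance from $E_S$ to the other holes, and put $I(S):=R/\rho$.

\begin{lemma}\label{dilate}
Suppose that $I(S)>2^{2L}$. Choose $x\in E_S$, with $x=0$ if $2\in S$. Let $\widetilde\Omega$ be the circle domain obtained by dilating $E_S$ about $x$ by the factor $\lambda:=2^{-L}R/\rho$.
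\begin{enumerate}[\rm(i)]
\item The new value of $I(S)$ is at most $2^{L+1}$. For any other $S'$, the new value of $I(S')$ is at most $\max\{1,(1+C2^{-L})I(S')\}$.
\item There are a linear bijection $\cT:H^\infty(\widetilde\Omega)\to H^\infty(\Omega)$ and a surjection $\tau:\Omega\to\widetilde\Omega$ such that $|\cT g-g\circ\tau|\lesssim2^{-L/2}\|g\|_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Before and after the dilation, $E_S$ lies in $\overline B(x,2^{-L}R)$, and the other holes lie outside $B(x,R)$. The bound for $I(S)$ is immediate. If $S'\subsetneq S$, then $I(S')$ is unchanged. If $S'$ contains $S$ or is disjoint from it, then the distance and the diameter defining $I(S')$ change by factors $1+O(2^{-L})$. In the remaining case, the new distance is at most $2^{-L}R$ and the new diameter is at least $R/2$. This proves (i).

For (ii), translate so that $x=0$. Write $g=g_-+g_+$ according to the negative and nonnegative powers in its Laurent series on $\lambda\rho<|z|<R$. Then $g_-$ extends analytically off the dilated holes, and $g_+$ extends analytically off the other holes. Put
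$$\cT g(z):=g_-(\lambda z)+g_+(z).$$
The same construction with $1/\lambda$ gives the inverse map. Let $\mu:=2^{-L/2}R$. By Cauchy's estimates, $|g_-(z)|\lesssim2^{-L/2}\|g\|_\infty$ for $|z|\ge\mu$, and $|g_+(z)-g_+(0)|\lesssim2^{-L/2}\|g\|_\infty$ for $|z|\le\mu$. So we can take $\tau(z):=z$ for $|z|\ge\mu$, $\tau(z):=\lambda z$ for $|z|\le\mu/\lambda$, and $\tau(z):=\mu$ in between.
\end{proof}

In this situation, $\widetilde f:=\cT^{-1}f$ satisfies $|f-\widetilde f\circ\tau|\lesssim2^{-L/2}$. If $g$ is a solution for $\widetilde f$, then $\cT g/(f\cdot\cT g)$ is a solution for $f$, provided that the denominator does not vanish. Writing $\widetilde\kappa:=\kappa(\widetilde\Omega,\widetilde f)$, we obtain
\begin{equation}\label{transfer}
\kappa(\Omega,f)\le\widetilde\kappa+C2^{-L/2}(1+\widetilde\kappa)^2
\end{equation}
whenever $2^{-L/2}(1+\widetilde\kappa)$ is small enough.

\begin{proof}[Proof of Theorem \ref{main}]
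Let $t_m:=1+1/m$. Let $\kappa_m$ be the supremum of $\kappa(\Omega,f)$ over all domains with at most $m$ holes and all $f$ with $\delta/t_m\le|f|\le t_m$. Put
$$L:=L_0m^2,\qquad b_m:=C_0\Log_j(L_0m^3).$$
We choose $C_0$ large, and then $L_0$ large, depending only on $j,n,\delta$. We prove by induction that
\begin{equation}\label{induct}
\kappa_m\le b_m\prod_{i=2}^m(1+i^{-2})^2 .
\end{equation}
The product is less than $4$, so this implies the theorem. The case $m=1$ is Carleson's theorem.

Let $m\ge2$. Holes that are points can be filled in, so we may assume that there are exactly $m$ holes and that none is a point. By Koebe's theorem, we may assume that $\Omega$ is a circle domain. Go once through all the sets $S$, applying Lemma \ref{dilate} whenever $I(S)>2^{2L}$. After at most $2^m$ steps we reach a circle domain $\Omega^*$ with data $f^*$. If $L_0$ is large, then
$$I(S)\le2^{2L+1}\ \mbox{ for all }S,\qquad\delta/t_{m-1}\le|f^*|\le t_{m-1}.$$

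If $\Omega^*$ has a splitting annulus, then Lemma \ref{split} gives $\kappa(\Omega^*,f^*)\le(1+m^{-2})\kappa_{m-1}$.

Suppose that it has none. We claim that all radii are at least $r_0:=2^{-10mL}$. Otherwise, let $x$ be the center of a smaller hole. Consider the at most $2m$ numbers given by the least and greatest distances from $x$ to each hole. Some interval $[\rho,2^{3L}\rho]\subset(r_0,1/4)$ contains none of them. Each hole then lies inside the annulus $\{\rho<|z-x|<2^{3L}\rho\}$, lies outside it, or crosses it. The set $S$ of holes lying inside is nonempty. If no hole crosses, then $I(S)\ge(2^{3L}-1)/2$, which is impossible.

So some hole crosses, and at least two holes meet $\overline B(x,\rho)$. At least two holes also meet the exterior of the annulus. This is clear if the crossing hole is not $E_1$. If it is $E_1$, then $|x|\ge3/4$, and $E_2$, which contains $0$, is a second one. Thus there is a splitting annulus, a contradiction that proves the claim.

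Similarly, two holes at distance less than $2^{-L}r_0$ would give a splitting annulus centered at a point of one that is nearest to the other. So Lemma \ref{fat} applies with $r=2^{-L}r_0$. It gives $\kappa(\Omega^*,f^*)\le b_m$ if $C_0$ is large, independently of $L_0$.

In both cases,
$$\kappa(\Omega^*,f^*)\le(1+m^{-2})\max\{\kappa_{m-1},b_m\}\le4b_m .$$
We now undo the dilations one at a time, using \eqref{transfer}. The total increase is at most $C2^m2^{-L/2}(4b_m+2)^2$, which is less than $m^{-2}$ for all $m$ once $L_0$ is large. Hence $\kappa(\Omega,f)\le(1+m^{-2})^2\max\{\kappa_{m-1},b_m\}$, and \eqref{induct} follows.
\end{proof}

\end{document}
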